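\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\alph*)}}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\DeclareMathOperator{\ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Amp}{Amp}
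\DeclareMathOperator{\cone}{cone}
\newcommand\Db{\mathrm D^{\mathrm b}}

\title{Orthogonal objects and Ulrich bundles on cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bridgeland semistability in the Kuznetsov component of a smooth cubic fourfold $X$ is detected by orthogonal objects, as in Faltings' criterion for vector bundles on a curve. We then identify the Ulrich bundles on $X$ with the semistable objects orthogonal to the residue field of the cone over $X$. We deduce that, on every smooth cubic fourfold, the moduli space of Ulrich bundles with any given Chern character is irreducible if it is non-empty. We also describe asymptotically the Chern characters of stable Ulrich bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\PP^5$ be a smooth complex cubic fourfold with hyperplane class $H$. An \emph{Ulrich bundle} on $X$ is a non-zero vector bundle $E$ such that $H^\bullet(X,E(-jH))=0$ for $0\le j\le3$. Those of rank $r$ correspond to the ways of writing the $r$-th power of the equation of $X$ as the determinant of a matrix of linear forms. They belong to the Kuznetsov component, which is defined by
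$$\Db(X)=\langle\ku(X),\cO_X,\cO_X(H),\cO_X(2H)\rangle .$$

On a cubic threefold, stable Ulrich bundles exist in every rank at least $2$ by Lahoz, Macr\`i and Stellari~\cite{LMS}, and their moduli spaces are irreducible by Feyzbakhsh and Pertusi~\cite{FP}. There the Kuznetsov component resembles the derived category of a curve. For a fourfold it resembles that of a K3 surface, and the Chern character of an Ulrich bundle is no longer determined by its rank. This paper addresses both irreducibility and existence for all smooth cubic fourfolds.

\subsection{Main results}
Let $\cN$ be the numerical Grothendieck group of $\ku(X)$, with the Mukai pairing $\langle-,-\rangle=-\chi(-,-)$. Let $\sigma_X$ be the stability condition of~\cite{BLMS}, and let $\Stab^\dagger$ be the component of the stability manifold containing it. Our first result is a general criterion for semistability.

\begin{Thm}[Theorem~\ref{thm-faltings}]\label{intro-1}
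Let $\sigma\in\Stab^\dagger$ have central charge $\langle a+iv,-\rangle$, where $a,v\in\cN$ are orthogonal. A non-zero object $T\in\cP_\sigma(-\frac12,\frac12]$ with $\langle v,T\rangle=0$ is $\sigma$-semistable if and only if
$$\Hom^\bullet(T,E)=0$$
for a general $\sigma$-stable object $E$ of class $mv$, for all $m\gg0$.
\end{Thm}

Our second result extends the irreducibility theorem of~\cite{FP} to dimension four. It requires no assumption on $X$ or on the class.

\begin{Thm}[Theorem~\ref{thm-ulrich}]\label{intro-2}
Every Ulrich bundle on $X$ is $\sigma_X$-semistable. For each $v\in\cN$, the moduli space $\mathfrak M^U(v)$ of Ulrich bundles of class $v$ is an open subspace of $M_{\sigma_X}(v)$, and it is irreducible if it is non-empty.
\end{Thm}

Finally, we apply Theorem~\ref{intro-1} to the existence problem. The lattice $\cN$ contains the standard $A_2$-lattice $\langle\lambda_1,\lambda_2\rangle$. Put $\lambda=-\lambda_2$ and $u=2\lambda_1+\lambda_2$. The classes of Ulrich bundles lie in the lattice $\Lambda=\lambda^\perp\subset\cN$, which has exactly one positive direction. If $v\in\Lambda$ has rank $r$, and $\kappa\in H^4(X,\mathbb Q)$ is the primitive part of $\ch_2(v)$, then
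\begin{equation}\label{eq-square}
v^2=\tfrac23r^2-\kappa^2 .
\end{equation}
Let $\Amp\subset\Lambda_\R$ be the set of classes of positive rank and positive square which pair positively with every $(-2)$-class of positive rank in $\Lambda$.

\begin{Thm}[Theorem~\ref{thm-cone}]\label{intro-3}
There is a convex cone $\cC\subset\Amp$, containing $u$ in its interior, with the following properties.
\begin{enumerate}
\item For $v\in\Lambda\cap\Amp$, some multiple of $v$ is the class of an Ulrich bundle if and only if $v\in\cC$. In this case $mv$ is the class of a stable Ulrich bundle for all $m\gg0$.
\item Every non-rigid stable Ulrich bundle has class in $\overline\cC$. Conversely, in a closed cone whose non-zero points are interior to $\cC$, all but finitely many points of $\Lambda$ are classes of stable Ulrich bundles.
\item The boundary of $\cC$ in $\Amp$ lies in the union of the hyperplanes $w^\perp$, where $w\in\cN\setminus\Z\lambda$ satisfies $w^2\ge-2$ and $1\le\langle\lambda,w\rangle\le3$.
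\end{enumerate}
\end{Thm}

For a very general member of most Hassett divisors, none of these hyperplanes meets the positive cone, and the answer is explicit.

\begin{Cor}[Corollary~\ref{cor-hassett}]\label{intro-4}
For $d$ in a set of discriminants of density one, the following holds on a very general special cubic fourfold of discriminant $d$. Every Ulrich bundle satisfies $\kappa^2\le\frac23r^2$. For every $\varepsilon>0$, all but finitely many classes in $\Lambda$ with $r>0$ and $\kappa^2\le(\frac23-\varepsilon)r^2$ are classes of stable Ulrich bundles.
\end{Cor}

The existence statements are asymptotic, and exceptions do occur: a very general cubic fourfold has no Ulrich bundle of class $u$; see~\cite{FK}. We do not list the exceptions or classify the rigid Ulrich bundles. Nor do we decide which of the hyperplanes in Theorem~\ref{intro-3}(c) actually bound $\cC$.

\subsection{Related works and motivation}
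Faenzi and Kim~\cite{FK} constructed stable Ulrich bundles of rank $6$ and class $2u$ on every smooth cubic fourfold. They related these to a Bridgeland moduli space and asked about the moduli spaces for the multiples of $u$; see~\cite[Question~1]{FK}. Casnati, Faenzi and Galluzzi~\cite{CFG} found numerical restrictions on Ulrich bundles on special cubic fourfolds, and examples of small rank. For cubic threefolds, the irreducibility theorem of~\cite{FP} was extended to all Bridgeland moduli spaces in~\cite{LLPZ}.

Theorem~\ref{intro-1} is modelled on Faltings' theorem for curves~\cite{Fal}. The usual proofs of that theorem count dimensions, using the vanishing of $\Ext^2$. On K3 surfaces, generic vanishing has been obtained by wall-crossing when $T$ is the structure sheaf~\cite{CNY}, and from elliptic fibrations in the study of strange duality~\cite{MO}. Here $T$ is an arbitrary semistable object, and in our application it has square $18$. We replace the dimension count by Mumford's argument with $2$-forms~\cite{Mum}, in the spirit of~\cite{SYZ}. If the vanishing failed, a general $E$ would give a rational curve in the moduli stack of $T$ with too many deformations.

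On the way we show that $\sigma_X$ is of Gepner type (Corollary~\ref{cor-gepner}). Stability conditions of this type were constructed by Toda~\cite{Tod1} for general cubic fourfolds containing a plane; see~\cite{ALT} for recent work on hypersurfaces. We need the property for $\sigma_X$ itself, and deduce it from the stability of lines proved by Li, Pertusi and Zhao~\cite{LPZ1}.

\subsection{Plan of the paper}
Section~\ref{sec-review} collects the results we use on moduli spaces and matrix factorisations. Section~\ref{sec-criterion} contains the proof of Theorem~\ref{intro-1}. In Section~\ref{sec-lines} we study how $\sigma_X$ behaves under the grade shift. The remaining results are proved in Section~\ref{sec-ulrich}.

\section{Stability conditions and matrix factorisations}\label{sec-review}

\subsection{Review on the Kuznetsov component}
The Serre functor of $\ku(X)$ is $[2]$. We often use the same letter for an object and its class. A stable object $A$ has $\ext^1(A,A)=A^2+2$. Two non-isomorphic stable objects $A,A'$ of the same phase have $\langle A,A'\rangle=\ext^1(A,A')\ge0$.

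A line $\ell\subset X$ determines objects $F_\ell,P_\ell\in\ku(X)$ by the triangles
\begin{equation}\label{eq-lines}
F_\ell\to\cO_X^{\oplus4}\to\cI_\ell(H),\qquad\cO_X(-H)[1]\to P_\ell\to\cI_\ell .
\end{equation}
Their classes are $\lambda_1$ and $\lambda_1+\lambda_2$, where $\lambda_i^2=2$ and $\langle\lambda_1,\lambda_2\rangle=-1$. By~\cite{AT}, the lattice $\cN$ is even of signature $(2,\rho)$, and $A_2^\perp\subset\cN$ is the lattice of primitive Hodge classes in $H^4(X,\Z)$ with the sign changed. Since $u$ has rank $3$ and square $6$, this gives \eqref{eq-square}. Smooth cubic fourfolds of discriminant $2$ or $6$ do not exist~\cite{Has}. Hence no sublattice of rank three containing $A_2$ has discriminant $\pm2$, and $A_2^\perp$ contains no $(-2)$-class.

We write $\cP_\sigma$, or simply $\cP$, for the slicing of a stability condition, and $\phi^\pm$ for the extreme phases in a Harder--Narasimhan (HN) filtration. Consider the set of $\Omega\in\cN\otimes\C$ whose real and imaginary parts span a positive definite plane orthogonal to no $(-2)$-class. Sending a stability condition with central charge $\langle\Omega,-\rangle$ to $\Omega$ makes $\Stab^\dagger$ a covering space of a connected component of this set~\cite[Theorem~29.1]{BLM+}. For $\sigma_X$ the plane is $A_2\otimes\R$; see~\cite[Section~9]{BLMS}.

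\subsection{Moduli spaces}
We use the following results.

\begin{Thm}\label{thm-known}
Let $\sigma\in\Stab^\dagger$, and let $v=mv_0$ with $v_0\in\cN$ primitive and $m\ge1$.
\begin{enumerate}
\item The $\sigma$-semistable objects of class $v$ and fixed phase form an open substack of finite type of the stack of objects. It has a proper good moduli space $M_\sigma(v)$, and its closed points are the polystable objects.
\item Suppose $\sigma$ is $v$-generic. Then $M_\sigma(v)$ is non-empty if and only if $v_0^2\ge-2$, and in this case it is irreducible. If $v^2>0$, its stable locus is non-empty and smooth of dimension $v^2+2$.
\item All the objects $P_\ell$ are $\sigma_X$-stable, and they identify $M_{\sigma_X}(\lambda_1+\lambda_2)$ with the Fano variety of lines $F(X)$. The Mukai homomorphism $(\lambda_1+\lambda_2)^\perp\to H^2(F(X),\Z)$ is injective.
\end{enumerate}
\end{Thm}

Part (a) is~\cite[Theorem~21.24]{BLM+}, and (c) is~\cite[Theorem~1.1]{LPZ1} together with~\cite[Theorem~29.2]{BLM+}. The latter gives (b) for $m=1$. For $m\ge2$ and $v_0^2>0$, see~\cite{LPZ2,Sac}. For $v_0^2\le0$ all stable factors have class $v_0$, so $M_\sigma(v_0)^m$ surjects onto $M_\sigma(v)$. (When $v_0^2=0$, this is because the objects of the K3 surface $M_\sigma(v_0)$ form a spanning class.) Since semistability is a closed condition on $\sigma$, the space $M_\sigma(v)$ is non-empty for every $\sigma$ when $v_0^2\ge-2$.

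Let $E_1,\dots,E_n$ be distinct stable objects of the same phase, and let $Q$ be a quiver whose double is their Ext-quiver. The derived endomorphism algebra of $\bigoplus E_i$ is formal~\cite{Dav,CPZ}. By Koszul duality (see~\cite{Tod2}), the extension closure of the $E_i$ is therefore equivalent to the category of finite-dimensional nilpotent modules over the preprojective algebra $\Pi(Q)$. The Cartan form of $Q$ is the pullback of $-\langle-,-\rangle$.

\begin{Thm}[\cite{BS}]\label{thm-BS}
If $\alpha$ is a positive root of $Q$ and $\theta$ is a rational weight with $\theta(\alpha)=0$, there is a $\theta$-semistable $\Pi(Q)$-module of dimension vector $\alpha$.
\end{Thm}

The module can be chosen nilpotent. Indeed, the map from the $\theta$-semistable quiver variety to the affine one is proper and equivariant for scaling, so its image contains the origin.

\subsection{Matrix factorisations}
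Let $S=\C[x_0,\dots,x_5]$, let $f$ be the equation of $X$, and let $k$ be the residue field of $R=S/(f)$ at the origin. By Orlov's theorem~\cite{Orl}, the functor
$$G\longmapsto\bigoplus_{j\ge i}R\Gamma(X,G(jH))$$
is an equivalence from $\ku(X)$ to the graded singularity category of $R$. It does not depend on $i\in\{-2,-1,0,1\}$. We use it to identify the two categories. The grade shift satisfies $(3)\cong[2]$, so the autoequivalence
$$\tau=(-1)[1]$$
satisfies $\tau^2\cong(1)$ and $\tau^3\cong[1]$. For a line $\ell$ with homogeneous coordinate ring $R_\ell$, set
$$L_j(\ell)=\tau^{j-5}R_\ell,\qquad K_j=\tau^{j-6}k,\qquad K=K_0 .$$
Applying Orlov's functor to \eqref{eq-lines}, with $i=-1$ and $i=0$ respectively, gives $L_1(\ell)=F_\ell$ and $L_2(\ell)=P_\ell$. The Koszul resolution of $k$ over $R_\ell$ shows that
\begin{equation}\label{eq-koszul}
K_j\ \text{ is an iterated extension of }\ L_{j-1}(\ell),\ L_j(\ell)^{\oplus2},\ L_{j+1}(\ell).
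\end{equation}

Every object $G$ is represented by a minimal matrix factorisation $V_1\to V_0\to V_1(3)$ of $f$, with $V_i$ graded free $S$-modules. Morphisms from $G$ to the shifts of a module are computed by the associated periodic complex~\cite{Buc}. We give a summand $S(-a)$ of $V_i$ the \emph{weight} $3i-2a+6$. Then
\begin{equation}\label{eq-weight}
\hom(G,K_j)=\text{the number of summands of weight }j .
\end{equation}
A matrix entry of degree $e\ge1$ goes from weight $j$ to weight $j+2e-3$.

\begin{Lem}\label{lem-hom}
If $\ell$ and $\ell'$ are disjoint, then $\hom(L_0(\ell),L_j(\ell'))$ equals $1,2,1$ for $j=2,3,4$, and vanishes otherwise. Moreover $\Hom(L_0(\ell),L_1(\ell))\ne0$.
\end{Lem}

\begin{proof}
Write $f=\sum_{i=1}^4l_iq_i$, where the $l_i$ are the equations of $\ell$. Then $R_\ell$ is represented by the Koszul factorisation. So $\bigoplus_j\Hom(R_\ell,\tau^jR_{\ell'})$ is the cohomology of $\bigwedge^\bullet\C^4\otimes R_{\ell'}$, where $\bigwedge^i\C^4\otimes(R_{\ell'})_e$ has degree $j=i+2e$. The differential has degree $3$ and is the sum of exterior multiplication by $l$ and contraction with $q$.

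If the lines are disjoint, we may assume that $l_1,l_2$ are coordinates on $\ell'$ and that $l_3,l_4$ vanish on it. The cohomology of multiplication by $l$ then has dimensions $1,2,1$ in degrees $2,3,4$, and there is no room for further differentials. If $\ell=\ell'$, the cohomology in degree $1$ is the kernel of $q\colon\C^4\to(R_\ell)_2\cong\C^3$.
\end{proof}

It follows that $\langle L_i,L_j\rangle=2\cos\frac{\pi(i-j)}3$. In particular $L_0-L_1+L_2$ is an isotropic class in $A_2^\perp$, so it is zero. Thus all the $L_j$ have class in $A_2$, and
$$[L_0]=\lambda,\qquad[L_1]+[L_2]=u,\qquad[K_j]=3[L_j].$$

\section{A cohomological criterion for semistability}\label{sec-criterion}

In this section we prove the following theorem.

\begin{Thm}\label{thm-faltings}
Let $\sigma\in\Stab^\dagger$ have central charge $Z=\langle a+iv,-\rangle$, where $a,v\in\cN$ are orthogonal. Let $0\ne T\in\cP(-\frac12,\frac12]$ satisfy $\langle v,T\rangle=0$. The following are equivalent:
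\begin{enumerate}
\item $T$ is $\sigma$-semistable;
\item $\Hom^\bullet(T,E)=0$ for some $E\in\cP(\frac12)$ whose class is a positive multiple of $v$;
\item for all $m\gg0$, a general $E\in M_\sigma(mv)$ is stable and satisfies $\Hom^\bullet(T,E)=0$.
\end{enumerate}
\end{Thm}

The stability condition need not be generic, so we first check that ``general'' makes sense. The argument adapts the theory of quiver varieties of~\cite{CB,BS}.

\begin{Prop}\label{prop-irr}
For every $\sigma\in\Stab^\dagger$ and $w\in\cN$, the space $M_\sigma(w)$ is irreducible or empty.
\end{Prop}

\begin{proof}
After acting by $\widetilde{\mathrm{GL}}{}^+_2(\R)$, we may assume that the phase is $\frac12$ and that $Z=\langle a+ib,-\rangle$ with $a,b\in\cN_\R$ orthogonal. The classes of non-zero objects of $\cP(\frac12)$ lie in $a^\perp$, which has signature $(1,\rho)$, and they pair positively with $b$.

Suppose $\langle w,A\rangle<0$ for some stable $A\in\cP(\frac12)$. Then $A$ is a stable factor of every semistable object of class $w$, so adding $A$ gives a surjection $M_\sigma(w-[A])\to M_\sigma(w)$. This step can be repeated only finitely many times, by the support property. So we may assume that $w\neq0$ and that $\langle w,A\rangle\ge0$ for all stable $A\in\cP(\frac12)$.

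Choose a $w$-generic $\sigma'$ near $\sigma$ with rational central charge $Z'$, and put $\theta=\Im(Z'/Z'(w))$. There are only finitely many classes of possible destabilising objects. Hence, for $\sigma'$ close enough, the $\sigma'$-semistable objects of class $w$ are the $\theta$-semistable objects of $\cP(\frac12)$ of that class. By Theorem~\ref{thm-known}(b), it is enough to show that $M_{\sigma'}(w)\to M_\sigma(w)$ is surjective.

Take a polystable object $\bigoplus E_i^{\oplus\alpha_i}$ of class $w$, with quiver $Q$. Write $\alpha=\sum\alpha^{(c)}$ and $w=\sum w_c$ according to the connected components of $Q$. For $i$ in the component $c$ we have $\langle w_c,E_i\rangle=\langle w,E_i\rangle\ge0$. So $\alpha^{(c)}$ lies in the fundamental region and is a positive root, and $w_c^2\ge0$. The $w_c$ are mutually orthogonal and lie in the closed positive cone of $a^\perp$. They are therefore all proportional to $w$, which gives $\theta(\alpha^{(c)})=0$. Theorem~\ref{thm-BS} now provides a nilpotent $\theta$-semistable module of dimension $\alpha$. This is a $\sigma'$-semistable object with the prescribed $\sigma$-stable factors.
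\end{proof}

\subsection{Filtrations of a very general object}

\begin{Lem}\label{lem-mumford}
Let $E$ be a very general point of an irreducible moduli space of stable objects in $\ku(X)$. If $E$ is an iterated extension of objects $A_1,\dots,A_s\in\ku(X)$, then
$$\ext^1(E,E)\le\sum_i\ext^1(A_i,A_i).$$
\end{Lem}

\begin{proof}
Let $\cE$ be a perfect complex on $B\times X$, with $B$ smooth and affine. The class $\ch_3(\cE)\in H^3(\Omega^3_{B\times X})$ has a K\"unneth component in $H^0(\Omega^2_B)\otimes H^3(\Omega^1_X)$. The second factor is one-dimensional, so we obtain a $2$-form $\omega_\cE$ on $B$, which is additive in exact triangles. By Kuznetsov and Markushevich~\cite{KM}, its value at $b$ is the pullback, under the Kodaira--Spencer map, of an alternating form on $\Ext^1(\cE_b,\cE_b)$. For $\cE_b\in\ku(X)$ this form is given by Serre duality and is non-degenerate.

The moduli space is smooth. Choose an \'etale chart $B_0$ carrying a universal family, and a countable algebraically closed field $k_0\subset\C$ over which $X$, $B_0$ and the family are defined. A very general $E$ lies over the generic point of the $k_0$-variety $B_0$. Its filtration is defined over a finitely generated extension of $k_0(B_0)$. So it spreads out to a filtration of the universal family $\cE$, with factors $\cA_i$, over a smooth affine variety $B$ which is smooth over $B_0$. At the given complex point of $B$, the form $\omega_\cE=\sum\omega_{\cA_i}$ has rank $\ext^1(E,E)$, while $\omega_{\cA_i}$ has rank at most $\ext^1(A_i,A_i)$.
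\end{proof}

\begin{Lem}\label{lem-segre}
Let $\sigma$ be as in Theorem~\ref{thm-faltings}, and let $E$ be as in Lemma~\ref{lem-mumford}, of class $w=mv$. Suppose $E$ is an iterated extension of $\sigma$-stable objects $A_i$. Put $x_i=\langle a,A_i\rangle$ and $y_i=\langle w,A_i\rangle$. Assume that $\sum|x_i|\le2c$, that all $y_i\ge0$, and that at least two of the $y_i$ are positive. Then the least positive $y_i$ is at most $4c^2+4c+2$.
\end{Lem}

\begin{proof}
Let $n\ge2$ be the number of positive $y_i$, and let $\mu$ be the least of them. Since $\sum y_i=w^2$, we have
$$(w^2)^2-\sum y_i^2=\sum y_i(w^2-y_i)\ge(n-1)\mu\,w^2 .$$
If $y_i=0$ then $x_i\ne0$, so there are at most $n+2c$ factors. The orthogonal complement of $a$ and $w$ is negative definite, so $A_i^2\le x_i^2/a^2+y_i^2/w^2$. By Lemma~\ref{lem-mumford},
$$w^2+2\le\sum(A_i^2+2)\le4c^2+w^2-(n-1)\mu+2n+4c .$$
Hence $(n-1)(\mu-2)\le4c^2+4c$.
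\end{proof}

\begin{Cor}\label{cor-stable}
Let $\sigma$ be as in Theorem~\ref{thm-faltings}. If $\langle mv,A\rangle\ge3$ for all stable $A\in\cP(\frac12)$, for example if $m\ge3$, then a general point of $M_\sigma(mv)$ is stable.
\end{Cor}

\begin{proof}
A very general stable object of class $mv$ for a nearby generic stability condition is $\sigma$-semistable. It has only one $\sigma$-stable factor, by Lemma~\ref{lem-segre} with $c=0$. We conclude by Proposition~\ref{prop-irr}.
\end{proof}

\subsection{Families over the projective line}
We write $h^\bullet$ and $\ext^\bullet$ for total dimensions. Let $p\colon\PP^1\times X\to\PP^1$ be the projection. For $W\in\Db(\PP^1)$, let $\varrho(W)$ be the largest total dimension of a derived fibre of $W$, and put $\delta(W)=h^\bullet(W)+h^\bullet(W(-1))$.

\begin{Lem}\label{lem-P1}
There are a finite set $\Sigma$ of line bundles on $X$ and a constant $C$ such that every $G\in\Db(\PP^1\times X)$ satisfies
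$$\ext^\bullet(G,G)\le C\,\max_{D\in\Sigma}\varrho\big(Rp_*(G\otimes D)\big)\,\max_{D\in\Sigma}\delta\big(Rp_*(G\otimes D)\big).$$
\end{Lem}

\begin{proof}
The structure sheaf of the diagonal of $X$ is a direct summand of a finite iterated extension of shifts of sheaves $D\boxtimes D'$, where $D,D'$ are line bundles. So $G$ is a direct summand of the corresponding iterated extension of the objects $Rp_*(G\otimes D)\boxtimes D'$. Apply $\Hom^\bullet(G,-)$ and use duality for $p$. It then suffices to prove that
$$\ext^\bullet(W,W')\le\varrho(W)\delta(W')+\varrho(W')\delta(W)\qquad\text{for }W,W'\in\Db(\PP^1).$$

Decompose $W$ and $W'$ into shifts of line bundles and of indecomposable torsion sheaves. A pair of line bundles $V,V'$ contributes at most $\delta(V)+\delta(V')$. A pair containing a torsion sheaf $V$ contributes at most $\delta(V)$, and contributes nothing if the supports are disjoint. Each point lies in the support of at most $\varrho(W)$ summands of $W$ and at most $\varrho(W')$ summands of $W'$. Summing over all pairs gives the inequality.
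\end{proof}

\subsection{Proof of Theorem~\ref{thm-faltings}}
Clearly (c) implies (b). Assume (b), and suppose $T$ is not semistable. Then it has a quotient $T'\in\cP(-\frac12,0]$ in the heart $\cP(-\frac12,\frac12]$ with $\langle v,T'\rangle<0$. So $\chi(T',E)>0$. But $\Hom(T',E)\subset\Hom(T,E)=0$, and the other even Ext groups vanish by comparison of phases and Serre duality. This is a contradiction.

We now show that (a) implies (c). Here $T$ has phase $0$. By Proposition~\ref{prop-irr} we may treat its stable factors one at a time, so we assume $T$ is stable. Then $T$ is a simple object of the heart $\cB=\cP[0,1)$. Put $c=\langle a,T\rangle$ and take $m>4c^2+4c+2$. By Corollary~\ref{cor-stable}, a general $E\in M_\sigma(mv)$ is stable. The groups $\Ext^i(T,E)$ vanish for $i\ne0,1$, and those for $i=0,1$ have the same dimension $h$. We assume $h>0$ and bound $m$.

\medskip
\textbf{Step 1.} (A pencil of maps)
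Let $B$ be an affine \'etale chart of the stable locus, with universal family $\cE$, on which $\hom(T,\cE_b)=h$. After shrinking $B$, there is a morphism $\varphi\colon\cO_B\boxtimes T\to\cE$ which is non-zero on every fibre. Let $\cF$ be its cone. On each fibre we get an exact sequence in $\cB$,
$$0\to T\xrightarrow{\ \varphi\ }E\xrightarrow{\ \pi\ }F\to0 .$$
The map $\varphi$ extends to every first-order deformation of $E$, so $\xi\circ\varphi=0$ for all $\xi\in\Ext^1(E,E)$. By Serre duality, the map $\varphi_*\colon\Ext^1(E,T)\to\Ext^1(E,E)$ is zero. Since $\Hom(E,T)=0$, this gives $\hom(E,F)=1+h\ge2$ on every fibre. Shrinking $B$ again, we find $\eta\colon\cE\to\cF$ which is linearly independent of $\pi$ on every fibre. On $\PP^1\times B\times X$, put
$$\cG=\cone\big(\cO_{\PP^1}(-1)\boxtimes\cE\xrightarrow{\ t_0\pi+t_1\eta\ }\cO_{\PP^1}\boxtimes\cF\big)[-1].$$
Fix a very general $b\in B$. From now on $E$, $F$ and $G\in\Db(\PP^1\times X)$ denote the fibres of $\cE$, $\cF$ and $\cG$ at $b$.

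\medskip
\textbf{Step 2.} (The fibres of $G$ are semistable)
Take any non-zero map $E\to F$. Let $N$, $I$ and $N'$ be its kernel, image and cokernel in $\cB$. The stable factors of $N$ have phases in $[0,\frac12]$. Both $I$ and $N'$ are quotients of $E$, so their stable factors have phases in $[\frac12,1)$. Since $Z(N)=Z(T)+Z(N')$, we have
$$0\le\Re Z(N)=-\Re Z(I)\le c .$$
Also $\Im Z(I)>0$. If $\Im Z(N)$ were positive, Lemma~\ref{lem-segre} would apply to the stable factors of $N$ and $I$. This is impossible, as all the $y_i$ are divisible by $m$. Hence $\Im Z(N')=\Im Z(N)=0$, which gives $N'=0$ and $N\in\cP(0)$. Thus every fibre of $G$ over $\PP^1$ is semistable of phase $0$ and class $[T]$.

\medskip
\textbf{Step 3.} (A quadratic lower bound)
The pushforward of $\cG\otimes\cO_{\PP^1}(-1)$ to $B\times X$ is $\cE[-1]$. So the Kodaira--Spencer isomorphism $T_bB\to\Ext^1(E,E)$ factors through $\Ext^1(G,G)$, and
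\begin{equation}\label{eq-lower}
\ext^1(G,G)\ge m^2v^2+2 .
\end{equation}

\medskip
\textbf{Step 4.} (A linear upper bound)
Let $D\in\Sigma$ and $W=Rp_*(G\otimes D)$. By Step 2 and Theorem~\ref{thm-known}(a), the fibres of $G$ belong to a bounded family which does not depend on $m$. So $\varrho(W)$ is bounded independently of $m$. The definition of $G$ gives
$$\delta(W)=h^\bullet(F\otimes D)+h^\bullet(E\otimes D)\le2h^\bullet(E\otimes D)+h^\bullet(T\otimes D).$$
Fix a polystable object $E_0\in\cP(\frac12)$ of class $v$. The closure of the stable locus in the moduli stack surjects onto the irreducible space $M_\sigma(mv)$. So it contains every closed point of the stack, in particular $E_0^{\oplus m}$. By semicontinuity, $h^\bullet(E\otimes D)\le m\,h^\bullet(E_0\otimes D)$. Lemma~\ref{lem-P1} now gives $\ext^1(G,G)\le C'm$, with $C'$ independent of $m$. Together with \eqref{eq-lower}, this bounds $m$.\qed

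\section{Lines and the grade shift}\label{sec-lines}

From now on, $Z$ and $\cP$ refer to $\sigma_X$ unless we say otherwise. We normalise $\sigma_X$ by the action of $\widetilde{\mathrm{GL}}{}^+_2(\R)$ so that the $P_\ell$ have phase $\frac23$ and
\begin{equation}\label{eq-Z}
\langle x,w\rangle=2\,\Re\big(\overline{Z(x)}\,Z(w)\big)\qquad\text{for all }x\in A_2,\ w\in\cN .
\end{equation}

\begin{Lem}\label{lem-theta}
Let $A\ne0$ be semistable of phase $\phi(P_\ell)+\frac12$. Then the set of lines $\ell$ with $\Hom(P_\ell,A)\ne0$ is either $F(X)$ or a non-empty divisor.
\end{Lem}

\begin{proof}
The groups $\Ext^i(P_\ell,A)$ vanish for $i\ne0,1$, and $\chi(P_\ell,A)=0$ by \eqref{eq-Z}. So they are computed by a map between two vector bundles of the same rank on $F(X)$, and our set is the zero locus of its determinant. Up to sign, the first Chern class of the determinant line bundle is the image of $[A]$ under the Mukai homomorphism. It is non-zero by Theorem~\ref{thm-known}(c).
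\end{proof}

\begin{Prop}\label{prop-lines}
For a general line $\ell'$ and all $j\in\Z$, the object $L_j(\ell')$ is stable of phase $j/3$.
\end{Prop}

\begin{proof}
In this proof we subtract $\frac23$ from all phases, so that $P_\ell$ has phase $0$. We show that $E=\tau P_{\ell'}$ is stable of phase $\frac13$.

Let $U\subset F(X)$ be the set of lines $\ell$ disjoint from $\ell'$ such that no shift of $P_\ell$ is a stable factor of $E$. The lines through a general point of $X$ form a curve, and those through any point form a family of dimension at most $2$. So the complement of $U$ has codimension at least $2$. Let $\cH^q$ be the cohomology objects of $E$ for the heart $\cP[0,1)$. For $\ell\in U$ we have $\Ext^i(P_\ell,\cH^q)=0$ for $i\ne0,1$, so
$$\ext^n(P_\ell,E)=\hom(P_\ell,\cH^n)+\ext^1(P_\ell,\cH^{n-1}).$$
By Lemma~\ref{lem-hom}, the left-hand side is $1$ for $n=1$ and $0$ otherwise.

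Suppose $\cH^q\ne0$ and $\Hom(P_\ell,\cH^q)=0$ for all $\ell\in U$. We claim that
\begin{equation}\label{eq-claim}
\cH^q\in\cP[0,\tfrac12)\qquad\text{and}\qquad\Ext^1(P_\ell,\cH^q)\ne0\ \text{ for all }\ell\in U .
\end{equation}
Indeed, the first HN factor $A\subset\cH^q$ has $\Hom(P_\ell,A)=\Ext^2(P_\ell,A)=0$. So $\langle P_\ell,A\rangle\ge0$, and the phase of $A$ is at most $\frac12$. Equality is excluded by Lemma~\ref{lem-theta}. Then $\langle P_\ell,\cH^q\rangle>0$ by \eqref{eq-Z}, which proves the claim.

It follows that $\cH^q=0$ for $q\ne0,1$. We have $\cH^0\ne0$, because $\Hom(P_{\ell'},E)\ne0$ by Lemma~\ref{lem-hom}. By \eqref{eq-claim}, the object $\cH^0$ accounts for all of $\Ext^1(P_\ell,E)$, and a second application of \eqref{eq-claim} gives $\cH^1=0$. Thus $E\in\cP[0,\frac12)$. Each stable factor of $E$ pairs positively with $P_\ell$, and $\langle P_\ell,E\rangle=1$. So $E$ is stable, and its phase is $\frac13$ by \eqref{eq-Z}.

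The same argument with the arrows reversed shows that $\tau^{-1}P_{\ell'}$ is stable of phase $-\frac13$. Since $\tau^3\cong[1]$, this covers all $j$.
\end{proof}

Put $\zeta=e^{i\pi/3}$. We now have $Z(L_j)=\zeta^j$. As $\tau$ acts on $\cN$ by an isometry, \eqref{eq-Z} gives $Z\circ\tau=\zeta Z$ and
\begin{equation}\label{eq-ReIm}
\langle\lambda,-\rangle=2\,\Re Z,\qquad\langle u,-\rangle=2\sqrt3\,\Im Z .
\end{equation}

\begin{Cor}\label{cor-gepner}
We have $\tau\cP(\phi)=\cP(\phi+\frac13)$ for all $\phi$. In particular, the stable objects of class $[L_j]$ and phase $j/3$ are exactly the objects $L_j(\ell)$.
\end{Cor}

\begin{proof}
The slicing $\cP'(\phi)=\tau^{-1}\cP(\phi+\frac13)$ defines a stability condition with the same central charge $Z$. For a general line, $L_j$ lies in both $\cP(j/3)$ and $\cP'(j/3)$.

Let $G\in\cP'(\phi)$, and let $A\to G$ be its first HN factor for $\sigma_X$, of phase $\psi$. Choose $j$ with $\psi-j/3\in(\frac12,\frac56]$. Then $\chi(L_j,A)>0$, so $\Hom(L_j,A)\ne0$. This group injects into $\Hom(L_j,G)$ because $\psi-1<j/3$. Hence $\phi\ge j/3\ge\psi-\frac56$. Dually, $\phi^-(G)\ge\phi-\frac56$. Two stability conditions with the same central charge whose slicings are at distance less than $1$ are equal~\cite[Lemma~6.4]{Bri}. The last statement follows from Theorem~\ref{thm-known}(c).
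\end{proof}

The next lemma bounds the phases of an object in terms of its matrix factorisation.

\begin{Lem}\label{lem-bound}
If $\Hom(K_j,G)=0$ for all $j\ge0$, then $\phi^+(G)\le\frac12$. If $\Hom(G,K_j)=0$ for all $j\le3$, then $\phi^-(G)\ge\frac12$.
\end{Lem}

\begin{proof}
By \eqref{eq-koszul} and Proposition~\ref{prop-lines},
\begin{equation}\label{eq-Kphase}
K_j\in\cP\big[\tfrac{j-1}3,\tfrac{j+1}3\big].
\end{equation}
The two statements are dual, so we prove the first. Suppose $\phi^+(G)>\frac12$. If $\phi^+(G)<\frac23$, put $j=0$ and let $A$ be the part of the HN filtration of $G$ with phases greater than $\frac12$. Otherwise, choose $j\ge0$ with $\phi^+(G)\in[\frac{j+2}3,\frac{j+3}3)$, and let $A$ be the part with phases at least $\frac{j+2}3$. In both cases there is a triangle $A\to G\to A'$ with
$$0\ne A\in\cP\big(\tfrac j3+\tfrac12,\tfrac j3+1\big),\qquad A'\in\cP\big(-\infty,\tfrac{j+2}3\big).$$
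By \eqref{eq-Z} we have $\chi(K_j,A)>0$. By \eqref{eq-Kphase} and Serre duality, $\Ext^{2i}(K_j,A)=0$ for $i\ne0$, and $\Hom(K_j,A'[-1])=0$. So $0\ne\Hom(K_j,A)\subset\Hom(K_j,G)$, a contradiction.
\end{proof}

\section{Ulrich bundles}\label{sec-ulrich}

\subsection{Semistability and irreducibility}
Ulrich bundles are Gieseker semistable, and their Gieseker stable factors are again Ulrich~\cite[Theorem~2.9]{CH}. We denote by $\mathfrak M^U(v)$ the open subset of the Gieseker moduli space formed by those of class $v$.

A bundle $E$ of rank $r$ is Ulrich exactly when its module of twisted sections has a resolution
$$0\to S(-2)^{\oplus3r}\to S(-1)^{\oplus3r}\to\bigoplus_jH^0(E(jH))\to0 .$$
Thus the Ulrich bundles are the non-zero objects of $\ku(X)$ whose minimal matrix factorisation has only the weights $4$ and $5$.

\begin{Prop}\label{prop-ulrich}
The object $K_j$ is semistable of phase $j/3$. A non-zero object $G\in\ku(X)$ is an Ulrich bundle if and only if $G\in\cP(\frac12)$ and $\Hom(K,G)=0$.
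\end{Prop}

\begin{proof}
Let $E$ be an Ulrich bundle. By \eqref{eq-weight}, $\Hom(E,K_j)=0$ for $j\ne4,5$. By Serre duality, $\Hom(K_j,E)=0$ for $j\ne-2,-1$. So $E\in\cP(\frac12)$ by Lemma~\ref{lem-bound}, and $\Hom^\bullet(K,E)=0$.

By~\cite[Theorem~2]{FK}, there is an Ulrich bundle of class $2u$. By \eqref{eq-ReIm}, rescaling $\Re Z$ and $\Im Z$ puts $\sigma_X$ in the form required in Theorem~\ref{thm-faltings}, with $a=\lambda$ and $v=u$. In view of \eqref{eq-Kphase}, that theorem shows that $K\in\cP(0)$. Corollary~\ref{cor-gepner} then gives $K_j\in\cP(j/3)$.

Now let $G\in\cP(\frac12)$ satisfy $\Hom(K,G)=0$. Comparing phases in \eqref{eq-weight} and using Serre duality, we see that the weights of $G$ lie between $2$ and $7$. Weight $6$ does not occur by assumption. Neither does weight $3$, because $\chi(K,G)=0$. So the differential vanishes on any summand of weight $7$, and has no component into a summand of weight $2$. Since its square is $f$, there are no such summands. Hence $G$ is an Ulrich bundle.
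\end{proof}

In particular, by \eqref{eq-ReIm}, the class of an Ulrich bundle lies in $\Lambda$.

\begin{Thm}\label{thm-ulrich}
An Ulrich bundle is $\sigma_X$-semistable, and it is $\sigma_X$-stable if and only if it is Gieseker stable. The space $\mathfrak M^U(v)$ is isomorphic to the open subspace of $M_{\sigma_X}(v)$ defined by $\Hom(K,-)=0$. It is irreducible if it is non-empty.
\end{Thm}

\begin{proof}
For $G\in\cP(\frac12)$, the only possibly non-zero groups $\Ext^i(K,G)$ are those for $i=0,1$, and they have the same dimension. So the condition $\Hom(K,G)=0$ is preserved by subobjects, quotients and extensions in $\cP(\frac12)$. By Proposition~\ref{prop-ulrich}, each of the two notions of stability then says that the bundle is not an extension of two Ulrich bundles.

It also follows that the stack of Ulrich bundles of class $v$ is an open substack of the Bridgeland moduli stack which is a union of S-equivalence classes. The same is true in the Gieseker moduli stack. The isomorphism follows from the uniqueness of good moduli spaces, and irreducibility follows from Proposition~\ref{prop-irr}.
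\end{proof}

\subsection{Stability of the residue field}

\begin{Prop}\label{prop-K}
The object $K$ is $\sigma_X$-stable.
\end{Prop}

\begin{proof}
Since $u+\lambda=2[L_1]$, formula \eqref{eq-ReIm} shows that $Z$ takes integer values on $\cP(0)$. We have $Z(K)=3$. So if $K$ is not stable, it has a stable subobject or quotient $A\in\cP(0)$ with $Z(A)=1$. The two cases are dual, and we treat that of a subobject.

The weights of $L_0(\ell)$ are $1,\dots,5$, so $\Hom(L_0(\ell),K)=0$. Hence $A$ is not of the form $L_0(\ell)$. By Corollary~\ref{cor-gepner}, we have $[A]=\lambda+\gamma$ with $0\ne\gamma\in A_2^\perp$. As $A^2\ge-2$ and $\gamma^2\ne-2$, we get $\gamma^2=-4$ and $A^2=-2$.

There are no non-zero maps from $A$ to $L_{-1}(\ell)$ or to $L_0(\ell)$. So \eqref{eq-koszul} gives a non-zero map $A\to L_1(\ell)$ for every $\ell$. It is injective in $\cP[0,1)$. Its cokernel $I$ lies in $\cP(\frac13,1)$ and has class $[L_2]-\gamma$, of square $-2$.

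We claim that every stable factor $w$ of $I$ has square $-2$. Write $Z(w)=x\zeta-y$ with $x,y>0$. Then $\langle L_2,w\rangle=x+y$ and $\langle u,w\rangle=3x$ are integers, and the pairs $(x,y)$ add up to $(1,1)$. If $I$ is not stable, these pairs must be $(\frac13,\frac23)$ and $(\frac23,\frac13)$. The projection of $w$ to $A_2\otimes\mathbb Q$ then has square $\frac23$, so $w^2\le0$. If $w^2=0$, the lattice $A_2+\Z w$ has discriminant $-2$, which is impossible. This proves the claim.

Thus every $L_1(\ell)$ is an iterated extension of rigid objects. This contradicts Lemma~\ref{lem-mumford}, since $\ext^1(L_1(\ell),L_1(\ell))=4$.
\end{proof}

\subsection{Existence}
The set $\Amp$ is an open convex cone. It contains $u$, because $\langle u,w\rangle$ is twice the rank of $w$ for $w\in\Lambda$. A $(-2)$-class in $\Lambda$ has non-zero rank, so no $(-2)$-class is orthogonal to both $\lambda$ and a point $x\in\Amp$. The covering property therefore gives a unique continuous family
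$$\sigma_x\in\Stab^\dagger,\qquad Z_x=\langle\lambda+ix,-\rangle\qquad(x\in\Amp),$$
such that $\sigma_u$ is obtained from $\sigma_X$ by rescaling $\Re Z$ and $\Im Z$.

The real part of $Z_x$ is constant, so the heart $\cA=\cP_{\sigma_x}(-\frac12,\frac12]$ does not depend on $x$; see~\cite{Bay}. Neither does the slice $\cP_{\sigma_x}(\frac12)$, which consists of the objects of $\cA$ with class in $\Lambda$. We define
$$\cC=\{x\in\Amp:\ K\text{ is }\sigma_x\text{-semistable}\}.$$
Equivalently, $x\in\cC$ if and only if $\langle x,K'\rangle\ge0$ for every quotient $K'$ of $K$ in $\cA$. So $\cC$ is a convex cone, closed in $\Amp$. By Proposition~\ref{prop-K} and the openness of stability, it contains $u$ in its interior.

\begin{Thm}\label{thm-cone}
The cone $\cC$ has the properties {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem~\ref{intro-3}.
\end{Thm}

\begin{proof}
For (a), apply Theorem~\ref{thm-faltings} to $\sigma_v$ and $T=K$. By Proposition~\ref{prop-ulrich}, the objects $E$ appearing there are exactly the Ulrich bundles of class $mv$.

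For (b), let $E$ be a non-rigid stable Ulrich bundle of class $v$. It pairs non-negatively with every stable object of $\cP(\frac12)$. Every $(-2)$-class of positive rank in $\Lambda$ is the class of an object of $\cP(\frac12)$, so $v\in\overline{\Amp}$. For $n\ge1$, the class $nv+2u$ lies in $\Amp$ and is the class of an Ulrich bundle. It lies in $\cC$ by (a), and hence $v\in\overline\cC$.

Conversely, let $\cC'$ be a closed cone with $\cC'\setminus\{0\}$ in the interior of $\cC$. Choose classes $v_1,\dots,v_s\in\Lambda\cap\cC$ which generate the group $\Lambda$, and which span a cone $\cC''$ containing $\cC'\setminus\{0\}$ in its interior. By (a), for some $m$ all the classes $mv_i$ and $(m+1)v_i$ are classes of Ulrich bundles. Taking direct sums, so is every element of the semigroup they generate. This semigroup is finitely generated, spans $\cC''$ and generates $\Lambda$ as a group. So it contains all the lattice points of some translate of $\cC''$; see~\cite{Kho}. In particular, it contains all but finitely many $v\in\Lambda\cap\cC'$.

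Discarding finitely many more classes, we may assume $v-2u\in\Amp$. Then $\langle v,A\rangle>2\langle u,A\rangle\ge2$ for every stable $A\in\cP(\frac12)$. By Corollary~\ref{cor-stable}, applied to $\sigma_v$, a general point of $M_{\sigma_X}(v)$ is stable. By Theorem~\ref{thm-ulrich}, it is also an Ulrich bundle.

For (c), let $x\in\Amp$ be a boundary point of $\cC$, and let $A_i$ be the $\sigma_x$-stable factors of $K$. They satisfy
$$A_i^2\ge-2,\qquad\langle x,A_i\rangle=0,\qquad\langle\lambda,A_i\rangle\ge1,\qquad\sum\langle\lambda,A_i\rangle=6 .$$
If all their classes were multiples of $\lambda$, they would remain stable of phase $0$ near $x$, and $x$ would be an interior point. Since the classes add up to $3\lambda$, at least two of them are not multiples of $\lambda$. One of these two has $\langle\lambda,A_i\rangle\le3$.
\end{proof}

\begin{Cor}\label{cor-hassett}
Suppose $H^{2,2}(X)\cap H^4(X,\Z)$ has rank $2$ and discriminant $d$. Suppose $d$ is divisible by a prime $p>13$ modulo which $2$, $5$ and $13$ are squares and $-3$ is not. Then $\cC$ is the whole positive cone of $\Lambda_\R$, and the conclusions of Corollary~\ref{intro-4} hold for $X$.
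\end{Cor}

\begin{proof}
The lattice $\cN$ has rank $3$ and discriminant $\pm d$; see~\cite{AT}. So $\Lambda\otimes\Z_p$ has an orthogonal basis $u,e$ with $p\mid e^2$. Hence, for every $y\in\Lambda\otimes\Z_p$, the number $6\langle y,y\rangle$ is a square modulo $p$.

Let $w\in\cN$ satisfy $w^2\ge-2$ and $0\le j=\langle\lambda,w\rangle\le3$, and put $y=w-\frac j2\lambda$. If $\langle y,y\rangle=w^2-j^2/2$ is negative, then $6\langle y,y\rangle$ is $-3$ times one of $1,4,5,8,9,13$. None of these numbers is a square modulo $p$. So $\langle y,y\rangle\ge0$, and $w^\perp$ misses the positive cone unless $w\in\Z\lambda$. The case $j=0$ shows that $\Lambda$ has no $(-2)$-class, so $\Amp$ is the positive cone. The other cases and Theorem~\ref{intro-3}(c) give $\cC=\Amp$.

Every Ulrich bundle is then an iterated extension of non-rigid stable ones, so its class lies in the closed positive cone. The conclusions follow from \eqref{eq-square} and Theorem~\ref{intro-3}(b).
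\end{proof}

The primes in Corollary~\ref{cor-hassett} have Dirichlet density $\frac1{16}$; an example is $191$. The sum of their reciprocals diverges, so the integers divisible by at least one of them have density one. This completes the proof of Corollary~\ref{intro-4}.

\end{document}
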